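\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\title{The motivic class of the classifying stack of $\mathrm{PGL}_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Num}{\mathrm{Num}}
\newcommand{\Chow}{\mathrm{Chow}}
\newcommand{\DM}{\mathrm{DM}_{\mathrm{gm}}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Var}{\mathrm{Var}}
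\newcommand{\Stck}{\mathrm{Stck}}

\begin{document}

\begin{abstract}
We show that, in the Grothendieck ring of algebraic stacks over $\Q$, the class of $B\PGL_p$ is not the inverse of the class of $\PGL_p$ when the prime $p$ lies outside a list of seventeen, the first case being $p=47$. The expected class formula is therefore false for split connected groups.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $k$ be a field of characteristic $0$ and let $K_0(\Stck_k)$ be the Grothendieck ring of algebraic stacks of finite type over $k$ with affine stabilizers. We write $\{\mathcal{X}\}$ for the class of a stack $\mathcal{X}$ and $\LL$ for the class of the affine line. T.\,Ekedahl showed in \cite{E1} that this ring is obtained from the Grothendieck ring of varieties $K_0(\Var_k)$ by inverting $\LL$ and the elements $\LL^i-1$, $i\geq 1$.

For a connected linear algebraic group $G$ over $k$, with classifying stack $BG$, the identity
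\[\{BG\}=\{G\}^{-1}\]
is known as the \textit{expected class formula}. It holds for special groups, and its point counting analogue over a finite field holds for all connected groups, by Lang's theorem. The question of its validity goes back to K.\,Behrend and A.\,Dhillon \cite{BD} and to Ekedahl. The formula has been proved for $\PGL_2$ and $\PGL_3$ by D.\,Bergh \cite{Be}, for the special orthogonal groups in \cite{DY} and \cite{TV}, and for $G_2$, $\mathrm{Spin}_7$ and $\mathrm{Spin}_8$ in \cite{PT}. F.\,Scavia \cite{Sc} found non-split tori for which it fails. As far as we know, the case of split groups has remained open.

In this note, we give a negative answer for the split groups $\PGL_p$.

Let $p$ be an odd prime. We set $K:=k(\mu_p)$ and $d:=[K:k]$, and we fix a generator $\sigma$ of the cyclic group $\Delta:=\mathrm{Gal}(K/k)$. It acts on $\mu_p$ by raising to some power $e$. Let $\zeta_d$ be a complex primitive $d$-th root of unity and set
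\[\OO:=\Z[\zeta_d],\qquad \pp:=(p,\;\zeta_d-e)\subset\OO .\]
We view $\OO$ as a quotient of $\Z[\Delta]$ by sending $\sigma$ to $\zeta_d$. Then $\pp$ is a prime ideal and the $\Delta$-module $\OO/\pp$ is isomorphic to $\mu_p$.

\begin{thm}[\textbf{Main Theorem}]\label{main}
If $\{B\PGL_p\}=\{\PGL_p\}^{-1}$ in $K_0(\Stck_k)$, then the ideal $\pp$ is principal.
\end{thm}

The same ideal governs Noether's problem for the cyclic group of order $p$: the field $k(x_1,\dots,x_p)^{\Z/p\Z}$ is rational over $k$ if and only if $\pp$ is principal (see \cite{Sw} and \cite{Le}). For $k=\Q$, B.\,Plans \cite{Pl} proved that this happens exactly when $p\leq 43$ or $p\in\{61,67,71\}$. This gives the following statement.

\begin{cor}\label{overQ}
Over $\Q$, the expected class formula fails for $\PGL_p$ for every prime $p\geq 47$ other than $61$, $67$ and $71$.
\end{cor}

The obstruction is arithmetic. It gives counterexamples over every finitely generated field of characteristic $0$ (Corollary \ref{fields}), but it vanishes when $k$ contains $\mu_p$. In particular, we do not decide the formula over algebraically closed fields.

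The proof uses Galois lattices of algebraic cycles as additive invariants of varieties. This idea is due to Ekedahl \cite{E2}, who showed in this way, building on R.\,Swan's example \cite{Sw}, that $\{B(\Z/47\Z)\}\neq 1$ over $\Q$. For $\PGL_p$, divisors give nothing and we use cycles of codimension $2$. The Brauer class of the universal Azumaya algebra is Galois invariant, but it appears in codimension $2$ twisted by $\mu_p$, and this is where the ideal $\pp$ comes from. To control the rest of the motive, we use stratifications of representations, in the manner of A.\,Vistoli \cite{Vi} and B.\,Totaro \cite{To}.

Section 2 contains the tools and the definition of the invariant. In section 3, we describe the motive of a variety approximating $B\PGL_p$, at $p$ and away from $p$. Theorem \ref{main} is proved in section 4. In section 5, we apply it to other base fields and to moduli spaces of tuples of matrices.

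\section{Materials}

In this section, $F$ is a field of characteristic $0$ and $\Lambda$ is a subring of $\Q$.

\subsection{Weight complexes}

We write $\Chow(F)$ for the covariant category of Chow motives with integral coefficients and $M(X)$ for the motive of a smooth projective variety $X$. The \textit{Tate motives} are the tensor powers $\Z\{a\}$, $a\in\Z$, of the Lefschetz motive.

Let $Y$ be a smooth quasi-projective variety. Choose a smooth projective compactification $X$ whose boundary is a divisor with simple normal crossings, and order the components of this divisor. Let $D^{(s)}$ be the disjoint union of their $s$-fold intersections, with $D^{(0)}=X$. The \textit{weight complex} of $Y$ is the complex
\[W(Y):\qquad \cdots\longrightarrow M(D^{(2)})\longrightarrow M(D^{(1)})\longrightarrow M(D^{(0)}),\]
whose differentials are the alternating sums of the inclusions. By \cite{GS}, there is a ring homomorphism
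\begin{equation}\label{GS}
K_0(\Var_F)\longrightarrow K_0(\Chow(F)),\qquad \{Y\}\longmapsto \sum_s(-1)^s\,[M(D^{(s)})].
\end{equation}

Let $\DM(F,\Lambda)$ be the category of geometric motives with coefficients in $\Lambda$, and let $M^c(Z)$ be the motive with compact support of a variety $Z$ (see \cite{Vo}). By \cite{Bo}, there is an exact functor from $\DM(F,\Lambda)$ to the bounded homotopy category of Chow motives with coefficients in $\Lambda$, which is the identity on Chow motives and sends $M^c(Y)$ to $W(Y)$.

\subsection{Tate varieties}

We say that a variety $Z$ over $F$ is \textit{$\Lambda$-Tate} if $M^c(Z)$ belongs to the thick subcategory of $\DM(F,\Lambda)$ generated by the Tate motives. This notion will be used through the next statement.

\begin{lem}\label{comparison}
Let $Y$ be a smooth quasi-projective $\Lambda$-Tate variety. Let $u:\Psi\rightarrow\Psi'$ be a morphism of additive functors from $\Chow(F)$ to $\Lambda$-modules which is bijective on the Tate motives. Then $\Psi(W(Y))\rightarrow\Psi'(W(Y))$ is a quasi-isomorphism. In particular, if $\Psi$ vanishes on the Tate motives, then $\Psi(W(Y))$ is acyclic.
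\end{lem}

\begin{proof}
The functors and the morphism $u$ extend to Chow motives with coefficients in $\Lambda$. The complexes on which $u$ is a quasi-isomorphism form a thick subcategory of the homotopy category. It contains the Tate motives, hence also $W(Y)$.
\end{proof}

The following properties are standard (compare \cite{To}).

\begin{lem}\label{tate}
\begin{enumerate}[\rm(i)]
\item A product of $\Lambda$-Tate varieties is $\Lambda$-Tate. If $Z'\subset Z$ is closed and two of the varieties $Z$, $Z'$, $Z\setminus Z'$ are $\Lambda$-Tate, then so is the third.
\item Let $Z'\rightarrow Z$ be a torsor under a vector bundle, or the projective bundle of a nonzero vector bundle. Then $Z'$ is $\Lambda$-Tate if and only if $Z$ is.
\item The same holds if $Z'$ is the complement of the zero section in a vector bundle of positive rank over $Z$, or a torsor over $Z$ under a split torus.
\item Let $f:Z'\rightarrow Z$ be a smooth projective morphism of smooth varieties. Suppose that $f_*(\xi)=c\,[Z]$ for some $\xi\in\CH(Z')$ and some integer $c$ invertible in $\Lambda$. If $Z'$ is $\Lambda$-Tate, then so is $Z$.
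\end{enumerate}
\end{lem}

\begin{proof}
Assertions (i) and (ii) follow from the K\"unneth formula, the localization triangle, homotopy invariance and the Projective Bundle Theorem.

For a vector bundle of rank $r>0$, the localization triangle of the zero section is
\[M^c(Z)\stackrel{\varepsilon}{\longrightarrow} M^c(Z)\{r\}\longrightarrow M^c(Z')\longrightarrow M^c(Z)[1].\]
So $Z'$ is $\Lambda$-Tate if $Z$ is. Conversely, suppose that $Z'$ is $\Lambda$-Tate. By the octahedral axiom, the cone of each iterate $\varepsilon^i:M^c(Z)\rightarrow M^c(Z)\{ir\}$ lies in the thick subcategory generated by the Tate motives. For any geometric motive $M$, one has $\mathrm{Hom}(M,M\{a\})=0$ for large $a$. Indeed, by duality, this reduces to the vanishing of the motivic cohomology $H^{i,j}$ of a smooth variety when $i-j$ exceeds its dimension. Thus $\varepsilon^i=0$ for large $i$, and $M^c(Z)\{ir\}$ is a direct summand of the cone. A torsor under a split torus is an iterated complement of the zero section in a line bundle. This proves (iii).

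In (iv), the transposed graph of $f$ multiplied by $\xi$ gives a morphism $M(Z)\rightarrow M(Z')$, whose composition with $f$ is $c$ by the Projection Formula. So $M(Z)$ is a direct summand of $M(Z')$. For a smooth variety, $M^c$ is a twist of the dual of $M$, and the conclusion follows.
\end{proof}

Note that (iv) applies to finite \'etale covers whose degree is invertible in $\Lambda$. Note also that, by (i), the complement of finitely many hyperplanes in a vector space is $\Z$-Tate.

\subsection{An invariant with values in the class group}

We return to the notation of the introduction. If $d=1$, then $\OO=\Z$ and Theorem \ref{main} is empty. \textit{From now on, we assume that $d>1$.}

For $M\in\Chow(k)$, let $\Num_j(M_K)$ be the group of cycles of dimension $j$ on $M_K$ modulo numerical equivalence. It is a free abelian group of finite rank with an action of $\Delta$. We set
\[\Phi_j(M):=\left(\Num_j(M_K)\otimes_{\Z[\Delta]}\OO\right)/\,\text{torsion}.\]
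This is an additive functor with values in finitely generated projective modules over the Dedekind ring $\OO$, and $\Phi_j(M\{1\})=\Phi_{j-1}(M)$. Since $\OO/(\zeta_d-1)$ is finite,
\begin{equation}\label{vanish}
\Phi_j(\Z\{a\})=0\quad\text{for all $j$ and $a$.}
\end{equation}

Let $\Cl(\OO)$ be the ideal class group, written additively, and let $\det:K_0(\OO)\rightarrow\Cl(\OO)$ be the Steinitz class. Composing (\ref{GS}) with $[M]\mapsto\sum_j\det(\Phi_j(M))\,t^j$, one gets a group homomorphism $K_0(\Var_k)\rightarrow\Cl(\OO)[t]$, which turns multiplication by $\LL$ into multiplication by $t$. The elements $t$ and $t^i-1$ act bijectively on Laurent series in $t^{-1}$. Hence this homomorphism extends to
\[\cl:K_0(\Stck_k)\longrightarrow\Cl(\OO)((t^{-1})).\]
The extension is linear over the ring
\[R:=\Z\left[\LL,\;\LL^{-1},\;(\LL^i-1)^{-1}:\ i\geq1\right].\]

\begin{lem}\label{cl}
\begin{enumerate}[\rm(i)]
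\item The homomorphism $\cl$ vanishes on the image of $R$.
\item Let $Z$ be an invariant locally closed subvariety of a representation of a linear algebraic group $G$. Then $\cl\{[Z/G]\}$ has degree at most $\dim Z-\dim G$ in $t$.
\end{enumerate}
\end{lem}

\begin{proof}
One has $\cl(1)=0$ by (\ref{vanish}), which gives (i). The degree of $\cl$ of a variety is at most its dimension, because its class is a combination of classes of smooth projective varieties of no larger dimension. For an embedding $G\subset\GL_m$, one has $\{[Z/G]\}=\{(\GL_m\times Z)/G\}\cdot\{\GL_m\}^{-1}$, and (ii) follows.
\end{proof}

\section{The motive of a classifying variety}

In the rest of the note, $G=\PGL_p$. We fix an embedding $G\subset\GL_m$ and denote by $E$ the variety of injective linear maps $k^m\rightarrow k^{m+2}$. It is an open subset of a representation of $\GL_m$, with complement of codimension $3$. It is also a Zariski locally trivial $\GL_m$-torsor over a grassmannian. We set
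\[Y:=E/G,\qquad n:=\dim Y.\]
The variety $Y$ is smooth and quasi-projective, and it is a Zariski locally trivial bundle over the grassmannian, with fiber $\GL_m/G$. Since $\{\GL_m/G\}=\{\GL_m\}\{BG\}$, one has
\begin{equation}\label{classY}
\{Y\}=\{E\}\,\{BG\},\qquad \{E\}=\LL^{\dim E}\prod_{i=3}^{m+2}(1-\LL^{-i}).
\end{equation}

For a closed subgroup $S\subset\GL_m$ and an invariant locally closed subvariety $Z$ of a representation of $S$, we write $E\times^SZ$ for $(E\times Z)/S$. It is locally closed in a vector bundle over $E/S$.

\begin{lem}\label{subgroups}
Let $F/k$ be a field extension and let $S$ be a closed subgroup of $\GL_m$ over $F$.
\begin{enumerate}[\rm(i)]
\item If $S$ is diagonalizable over $F$, then $E_F/S$ is $\Z$-Tate.
\item If $S$ is connected, has a split maximal torus, and the order of its Weyl group is invertible in $\Lambda$, then $E_F/S$ is $\Lambda$-Tate.
\end{enumerate}
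\end{lem}

\begin{proof}
We omit $F$ from the notation. Let $T_m\subset B_m\subset\GL_m$ be the groups of diagonal and of upper triangular matrices. The variety $E/B_m$ is a partial flag variety of $F^{m+2}$, and $E/T_m\rightarrow E/B_m$ is a tower of torsors under vector bundles. In (i), one can conjugate $S$ into $T_m$, and then $E/S\rightarrow E/T_m$ is a torsor under the split torus $T_m/S$. So (i) follows from Lemma \ref{tate}(ii) and (iii).

In (ii), let $T_S\subset B_S$ be a split maximal torus and a Borel subgroup of $S$. By (i) and Lemma \ref{tate}(ii), the variety $E/B_S$ is $\Z$-Tate. The morphism $E/B_S\rightarrow E/S$ is smooth and projective, and the top Chern class of its relative tangent bundle pushes forward to the order of the Weyl group. Lemma \ref{tate}(iv) applies.
\end{proof}

\begin{prop}\label{away}
The variety $Y$ is $\Z[1/p]$-Tate over $k$.
\end{prop}

\begin{proof}
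Let $Q\subset G$ be the stabilizer of a rational point of $\mathbb{P}^{p-1}$ and let $B\subset Q$ be a Borel subgroup. The variety $E/B$ is $\Z$-Tate by Lemma \ref{subgroups}(ii). The variety $Q/B$ is the variety of complete flags in the tangent space at that point. So $E/B\rightarrow E/Q$ is the flag bundle of a vector bundle, and $E/Q$ is $\Z$-Tate. Finally, $E/Q\rightarrow Y$ is a Severi--Brauer scheme of relative dimension $p-1$. The $(p-1)$-st power of the first Chern class of its relative tangent bundle pushes forward to $p^{p-1}[Y]$. One concludes by Lemma \ref{tate}(iv).
\end{proof}

At the prime $p$, one has to pass to the field $K$.

\begin{prop}\label{atp}
The variety $Y_K$ is $\Z_{(p)}$-Tate over $K$.
\end{prop}

\begin{proof}
In this proof, all varieties are over $K$ and Tate means $\Z_{(p)}$-Tate. We index the rows and columns of $p\times p$ matrices by $\Z/p\Z$. Let $T\subset G$ be the diagonal torus, let $C\subset G$ be the group of order $p$ generated by the cyclic permutation matrix $c$, and set $N:=T\rtimes C$.

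\begin{lem}\label{N}
The variety $E/N$ is Tate.
\end{lem}

\begin{proof}
Let $V$ be the space of matrices supported on the $p$ positions $(i,i+1)$. The group $N$ acts on $V$ by conjugation. For a nonempty subset $I\subset\Z/p\Z$, let $V_I\subset V$ be the locus where the entry $(i,i+1)$ is nonzero exactly for $i\in I$.

The proper nonempty subsets $I$ are permuted freely by $C$. Any $p-1$ of the $p$ weights of $V$ form a basis of the root lattice, which is the character group of $T$. Hence, for such an $I$, the torus $T$ acts transitively on $V_I$, and the stabilizer is a subtorus $T_I$. The stratum of $E\times^NV$ attached to the orbit of $I$ is therefore $E\times^TV_I=E/T_I$. It is Tate by Lemma \ref{subgroups}(i).

For $I=\Z/p\Z$, the group $N$ acts transitively on the variety of lines spanned by elements of $V_I$. The stabilizer of the line spanned by $c$ is the commutative group $A=\mu_p\times C$, where $\zeta\in\mu_p$ is mapped to the class of $\mathrm{diag}(1,\zeta,\dots,\zeta^{p-1})$. So $E\times^NV_I$ is a $\mathbb{G}_m$-torsor over $E/A$. Since $K$ contains the $p$-th roots of unity, $A$ is diagonalizable over $K$, and this stratum is also Tate.

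Thus $E\times^N(V\setminus 0)$ is Tate, and so is $E/N$ by Lemma \ref{tate}(iii).
\end{proof}

Let $\mathfrak{g}$ be the space of $p\times p$ matrices of trace zero, let $\mathfrak{t}\subset\mathfrak{g}$ be the subspace of diagonal matrices, and let $\mathfrak{t}^{\circ}\subset\mathfrak{t}$ be the open subset where the diagonal entries are distinct.

\begin{lem}\label{regular}
The variety $E\times^N\mathfrak{t}^{\circ}$ is Tate.
\end{lem}

\begin{proof}
Stratify $\mathfrak{t}$ according to the partition of the set $\Z/p\Z$ defined by the equalities between diagonal entries. Each stratum is a complement of hyperplanes in a vector space, with trivial action of $T$. As $p$ is prime, only two partitions are invariant under $C$. They give the strata $0$ and $\mathfrak{t}^{\circ}$. Every other orbit of strata contributes to $E\times^N\mathfrak{t}$ the product of $E/T$ with a complement of hyperplanes, which is Tate. The vector bundle $E\times^N\mathfrak{t}$ and its zero section are Tate by Lemma \ref{N}. One concludes by Lemma \ref{tate}(i).
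\end{proof}

We now stratify $\mathfrak{g}\setminus0$ by Jordan type. A type is an unordered list $(\lambda_1,\dots,\lambda_r)$ of nonempty partitions with $\sum|\lambda_i|=p$. The corresponding stratum $J$ consists of the matrices with $r$ distinct eigenvalues whose Jordan blocks have the sizes given by the $\lambda_i$. It is smooth and locally closed. Labelling the eigenvalues gives a $G$-equivariant finite \'etale cover
\[\mathfrak{z}^{\circ}\times G/S\longrightarrow J\]
of degree dividing $r!$. Here $\mathfrak{z}^{\circ}$ is the variety of $r$-tuples of distinct scalars $x_i$ with $\sum|\lambda_i|x_i=0$. The group $S$ is the centralizer in $G$ of the matrix in Jordan form with these eigenvalues, and it does not depend on the $x_i$.

The centralizer of such a matrix in $\GL_p$ is the extension of a product $\prod\GL_{m_j}$ by a unipotent group, where each $m_j$ counts the Jordan blocks with a given eigenvalue and a given size. The matrix is not scalar, so all the $m_j$ are less than $p$. Hence $S$ is connected, has a split maximal torus, and its Weyl group has order prime to $p$. By Lemma \ref{subgroups}(ii), the variety $\mathfrak{z}^{\circ}\times E/S$ is Tate. If $r<p$, it is a finite \'etale cover of $E\times^GJ$ of degree prime to $p$, so $E\times^GJ$ is Tate.

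If $r=p$, then $J$ is the set of regular semisimple matrices, and $E\times^GJ=E\times^{T\rtimes S_p}\mathfrak{t}^{\circ}$, where $S_p$ is the symmetric group. This variety has the finite \'etale cover $E\times^N\mathfrak{t}^{\circ}$, of degree $(p-1)!$. It is Tate by Lemmas \ref{regular} and \ref{tate}(iv).

Consequently, $E\times^G(\mathfrak{g}\setminus0)$ is Tate. By Lemma \ref{tate}(iii), so is $Y_K$.
\end{proof}

\section{Proof of Main Theorem}

Let $\bar{k}$ be an algebraic closure of $K$ and set $\Gamma:=\mathrm{Gal}(\bar{k}/k)$. A bar denotes the base change to $\bar{k}$. We fix a compactification of $Y$ over $k$ as in \S 2.1 and set $W:=W(Y)$. Our object of study is the complex of $\Delta$-lattices $P:=\Num_{n-2}(W_K)$. Since $\dim D^{(s)}=n-s$, it has only three terms,
\[P_2\longrightarrow P_1\longrightarrow P_0,\qquad P_s=\Num_{n-2}(D^{(s)}_K).\]

\begin{lem}\label{homology}
For any $a\geq1$, there are isomorphisms of $\Gamma$-modules
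\[H_0(P/p^a)\simeq\CH^2(\bar{Y})/p^a,\qquad H_2(P/p^a)\simeq\Br(\bar{Y})[p^a]\otimes\mu_{p^a}.\]
\end{lem}

\begin{proof}
For a variety $Z$ over $\bar{k}$, consider the cycle complex of \cite{Ro} with terms
\[C_q(Z):=\bigoplus_{z\in Z,\ \dim z=q}K^M_{q+2-n}(\bar{k}(z))/p^a,\]
where $K^M_*$ is Milnor $K$-theory, and denote its homology groups by $A_q(Z)$. One has $A_{n-2}(Z)=\CH_{n-2}(Z)/p^a$. By the Merkurjev--Suslin theorem \cite{MS} and purity for the Brauer group,
\[A_n(\bar{Y})=\ker\Big(K_2^M(\bar{k}(Y))/p^a\longrightarrow\bigoplus_{\mathrm{codim}\,y=1}\bar{k}(y)^{\times}/p^a\Big)\simeq\Br(\bar{Y})[p^a]\otimes\mu_{p^a}.\]

The sequence of complexes
\[\cdots\longrightarrow C_*(\bar{D}^{(1)})\longrightarrow C_*(\bar{D}^{(0)})\longrightarrow C_*(\bar{Y})\longrightarrow 0\]
is exact. Indeed, the part belonging to a point of the boundary is the augmented chain complex of a simplex, whose vertices are the components passing through that point. One gets a spectral sequence of $\Gamma$-modules
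\[E^1_{s,q}=A_q(\bar{D}^{(s)})\ \Longrightarrow\ A_{s+q}(\bar{Y}).\]

Correspondences act on the groups $A_q$, so $M\mapsto A_q(\bar{M})$ is an additive functor from $\Chow(K)$ to $\Z_{(p)}$-modules. The row $q$ of the $E^1$-page is its value on $W_K$. Its value on $\Z\{b\}$ is $K^M_{q+2-n}(\bar{k})/p^a$ if $b=q$, and $0$ otherwise. The Milnor $K$-groups of $\bar{k}$ are divisible in positive degrees. Hence, for $q\neq n-2$, this functor vanishes on all Tate motives, and the row $q$ is acyclic by Proposition \ref{atp} and Lemma \ref{comparison}. Therefore,
\[H_s\left(\CH_{n-2}(\bar{W})/p^a\right)\simeq A_{n-2+s}(\bar{Y}).\]

By the same two statements, the $\Gamma$-equivariant morphisms of complexes
\[\CH_{n-2}(\bar{W})/p^a\longleftarrow\CH_{n-2}(W_K)/p^a\longrightarrow P/p^a\]
are quasi-isomorphisms. It remains to take $s=0$ and $s=2$.
\end{proof}

\begin{lem}\label{modules}
For any $a\geq 1$, the group $\Delta$ acts trivially on $H_0(P/p^a)$, and the $\Delta$-module $H_2(P/p^a)$ is isomorphic to $\OO/\pp$.
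\end{lem}

\begin{proof}
Since the complement of $E$ has codimension $3$, one has $\CH^2(\bar{Y})=\CH^2(B\bar{G})$. Over $\mathbb{C}$, this group is infinite cyclic (see \cite{Vi}). Chow groups inject under extensions of algebraically closed fields, and $\bar{k}$ is a filtered union of algebraically closed fields which embed into $\mathbb{C}$. So $\CH^2(\bar{Y})$ is torsion-free of rank at most one. It contains a nonzero invariant element, namely the second Chern class of the adjoint representation. Hence $\Gamma$ acts trivially on it.

The $G$-torsor $E\rightarrow Y$ gives an exact sequence of $\Gamma$-modules
\[\Pic(\bar{E})\longrightarrow\Pic(\bar{G})\longrightarrow\Br(\bar{Y})\longrightarrow\Br(\bar{E})\]
(see \cite[Proposition 6.10]{Sa}). Its outer terms vanish, because $\bar{E}$ is an affine space minus a closed subset of codimension $3$. Moreover, $\Pic(\bar{G})$ is the character group of the center $\mu_p$ of $\mathrm{SL}_p$. So $\Br(\bar{Y})=\Z/p\Z$, with trivial action, and
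\[\Br(\bar{Y})[p^a]\otimes\mu_{p^a}\simeq\mu_p\simeq\OO/\pp.\]
Both assertions now follow from Lemma \ref{homology}.
\end{proof}

The next statement puts together the information at $p$ and the information away from $p$.

\begin{prop}\label{coefficient}
The coefficient of $t^{-\dim G-2}$ in $\cl\{BG\}$ is the class of $\pp$.
\end{prop}

\begin{proof}
By (\ref{classY}) and Lemma \ref{cl}(ii), this coefficient is equal to the coefficient of $t^{n-2}$ in $\cl\{Y\}$. The latter is $\sum_s(-1)^s\det(P'_s)$, where
\[P':=\Phi_{n-2}(W)\]
is a complex of finitely generated projective $\OO$-modules in degrees $0$, $1$ and $2$.

By (\ref{vanish}), Proposition \ref{away} and Lemma \ref{comparison}, the complex $P'[1/p]$ is acyclic. So the homology groups of $P'$ are finite $p$-groups, and they do not change when one tensors with $\Z_{(p)}$. Since $H_2(P')$ is contained in the torsion-free module $P'_2$, it is zero.

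The integer $d$ divides $p-1$, so $\OO\otimes\Z_{(p)}$ is a direct factor of the ring $\Z_{(p)}[\Delta]$. Let $\epsilon\in\Z_{(p)}[\Delta]$ be the corresponding idempotent. Then $P'\otimes\Z_{(p)}=\epsilon\,(P\otimes\Z_{(p)})$, whence
\[H_s(P'/p^a)=\epsilon\,H_s(P/p^a).\]
The idempotent $\epsilon$ acts as the identity on $\OO/\pp$. As $d>1$, it acts as zero on modules with trivial action. By Lemma \ref{modules}, one gets
\[H_0(P'/p^a)=0\quad\text{and}\quad H_2(P'/p^a)\simeq\OO/\pp\qquad\text{for all $a\geq1$.}\]
The first equality gives $H_0(P')=0$. Since $H_2(P')=0$, the universal coefficient sequence identifies $H_2(P'/p^a)$ with $H_1(P')[p^a]$. Taking $a$ large, one obtains $H_1(P')\simeq\OO/\pp$.

Consequently, in $K_0(\OO)$,
\[\sum_s(-1)^s\,[P'_s]=-[\OO/\pp]=[\pp]-[\OO],\]
and the Steinitz class of this element is the class of $\pp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
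The class $\{G\}=\{\GL_p\}/(\LL-1)$ is the image of a unit of the ring $R$. If $\{BG\}=\{G\}^{-1}$, then $\cl\{BG\}=0$ by Lemma \ref{cl}(i). By Proposition \ref{coefficient}, the ideal $\pp$ is principal.
\end{proof}

\section{Other base fields and moduli of matrices}

We keep the notation of the previous sections.

\begin{cor}\label{fields}
Let $k$ be a field of characteristic $0$.
\begin{enumerate}[\rm(i)]
\item If $23$ divides $[k(\mu_{47}):k]$, then the expected class formula fails for $\PGL_{47}$ over $k$. This applies to every number field of degree prime to $23$, and to $\Q_{\ell}$ for every prime $\ell\not\equiv\pm1\pmod{47}$.
\item If $k$ is finitely generated, then the formula fails for $\PGL_p$ over $k$ for all but finitely many primes $p$.
\end{enumerate}
\end{cor}

\begin{proof}
In (i), one has $d=23$ or $d=46$, so $\OO=\Z[\zeta_{23}]$ and $\pp$ has norm $47$. We recall Swan's argument. If $\pp$ had a generator, its norm to $\Q(\sqrt{-23})$ would be an algebraic integer of norm $47$. The equation $x^2+23y^2=188$ would then have a solution in integers. But none of $188$, $165$ and $96$ is a square.

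In (ii), the algebraic closure of $\Q$ in $k$ is a number field. For the primes $p$ which are unramified in it, one has $d=p-1$. The ideal $\pp$ is then a prime of $\Z[\zeta_{p-1}]$ above $p$, as for $k=\Q$. It is not principal when $p>71$, by \cite{Pl}.
\end{proof}

The failure of the formula is visible on classical varieties. For $r\geq2$, let $\mathcal{M}_{p,r}$ be the moduli space of absolutely irreducible $r$-tuples of $p\times p$ matrices, up to simultaneous conjugation. By \cite{Re}, its number of points over a finite field with $q$ elements is a polynomial in $q$.

\begin{prop}
Assume that $\pp$ is not principal. Then the class of $\mathcal{M}_{p,r}$ in $K_0(\Var_k)$ is not a polynomial in $\LL$, and the same is true in $K_0(\Stck_k)$.
\end{prop}

\begin{proof}
Let $V$ be the space of all $r$-tuples and let $Z\subset V$ be the closed subset of tuples which are not absolutely irreducible. The morphism $V\setminus Z\rightarrow\mathcal{M}_{p,r}$ is a $G$-torsor, so
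\[\{\mathcal{M}_{p,r}\}=\LL^{\dim V}\{BG\}-\{[Z/G]\}.\]
The tuples with an invariant subspace of dimension $i$ have codimension at least $(r-1)\,i\,(p-i)$. The assumption forces $p\geq5$, so $Z$ has codimension at least $3$. By Lemma \ref{cl}(ii) and Proposition \ref{coefficient}, the coefficient of $t^{\dim V-\dim G-2}$ in $\cl\{\mathcal{M}_{p,r}\}$ is the class of $\pp$, which is not zero. Lemma \ref{cl}(i) completes the proof.
\end{proof}

\end{document}
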